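\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\T}{\mathsf T}
\newcommand{\hh}{\mathsf h}
\newcommand{\les}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Equivariant Skyrme model]{On soliton resolution for the equivariant Skyrme model: weighted space approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equivariant Skyrme model is globally well-posed in its energy space, and that every finite energy solution, of any size and degree, scatters to the Skyrmion of that degree. For localized data we also find the leading term of the late-time tail, which is of order $t^{-5}$ and cubic in the radiation field. The convergence and the tail were predicted by Bizo\'n, Chmaj and Rostworowski. We rewrite the model as a semilinear equation whose inhomogeneous nonlinearity has a singularity of order $r^{-3/2}$, and absorb this singularity by a weighted Strichartz norm.
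\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the Cauchy problem for the equivariant Skyrme equation
\begin{equation}\label{maineq}
\left\{\begin{array}{l}
\partial_t(m^2\psi_t)-\partial_r(m^2\psi_r)+\sin2\psi\,\Big(1+\dfrac{\sin^2\psi}{r^2}+\psi_r^2-\psi_t^2\Big)=0\;\;\mbox{in}\;\;\R\times(0,\infty),\\[2mm]
(\psi,\psi_t)(0)=(\psi_0,\psi_1),
\end{array}\right.
\end{equation}
where $m=m(r,\psi)=(r^2+2\sin^2\psi)^{1/2}$. Skyrme \cite{sk} introduced the model to describe baryons as topological solitons of a pion field $U:\R^{1+3}\to SU(2)$. The equation \eqref{maineq} is its reduction to the hedgehog fields $U=\exp(i\psi(t,|x|)\,\vec\sigma\cdot x/|x|)$.

The energy of $\vec\psi=(\psi,\psi_t)$ is
\[
E(\vec\psi)=\int_0^\infty\Big(\frac{m^2}2(\psi_t^2+\psi_r^2)+\sin^2\psi+\frac{\sin^4\psi}{2r^2}\Big)dr.
\]
If it is finite, then $\psi$ has limits in $\pi\mathbb Z$ at $r=0$ and $r=\infty$. By the symmetries $\psi\mapsto\psi+\pi$ and $\psi\mapsto-\psi$, it is enough to consider the classes
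\[
\EE_n=\{(\psi_0,\psi_1):E(\psi_0,\psi_1)<\infty,\ \psi_0(0)=0,\ \psi_0(\infty)=n\pi\},\qquad n=0,1,2,\dots.
\]
The integer $n$ is the degree. The energy has a minimizer $(Q_n,0)$ in each $\EE_n$ \cite{kl}. It is a static solution, called the Skyrmion of degree $n$, and $Q_0=0$.

By a solution on an interval $I$ we mean a distributional solution such that $\vec\psi(t)\in\EE_n$ has locally bounded energy and is continuous in $t\in I$ as a distribution on $(0,\infty)$. A global solution scatters to $Q_n$ if there are solutions $\psi_\pm$ of the linear equation
\begin{equation}\label{lineq}
\psi_{tt}-\psi_{rr}-\frac2r\psi_r+\frac2{r^2}\psi=0,
\end{equation}
with radial data in $(\dot H^1\times L^2)(\R^3)$, such that
\begin{equation}\label{scat}
\lim_{t\to\pm\infty}\int_0^\infty\big|\partial_{t,r}\big(\psi-Q_n-\psi_\pm\big)(t,r)\big|^2r^2\,dr=0.
\end{equation}

On the basis of numerical and formal computations, Bizo\'n, Chmaj and Rostworowski \cite{bcr} predicted that solutions relax to the Skyrmion, and that the final stage of the relaxation is a nonlinear tail of order $t^{-5}$. The first prediction is the soliton resolution conjecture for \eqref{maineq}. Our purpose is to prove both.

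Let us recall what is known. Geba, Nakanishi and Rajeev \cite{gnr} proved scattering for data of degree zero that are small in critical norms. Li \cite{li} proved global regularity for large $H^4$ data, and Geba and Grillakis \cite{gg} lowered the regularity to $H^s$, $s>\frac72$. These two results do not determine the asymptotic behavior. The uniqueness of the Skyrmion goes back to McLeod and Troy \cite{mt}. The linear stability of $Q_1$ was proved with computer assistance by Creek, Donninger, Schlag and Snelson \cite{cdss}. Among related models, scattering to the soliton is known for wave maps outside a ball \cite{kls}, and for the Adkins--Nappi model under an a priori bound on a critical norm \cite{lr}. For \eqref{maineq} we know of no earlier proof of scattering to $Q_n$ when $n\ge1$, even for small perturbations, nor for large data when $n=0$.

Our main result is the following.
\begin{thm}\label{mainresult}
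Let $n\ge0$ and $(\psi_0,\psi_1)\in\EE_n$ with $E(\psi_0,\psi_1)\le E_0$. Then \eqref{maineq} has a unique solution $\psi$ on $\R$. It conserves the energy, satisfies
\begin{equation}\label{stbound}
\sup_{r>0}\int_\R|\psi(t,r)-Q_n(r)|^2\,dt\le C(n,E_0),
\end{equation}
and scatters to $Q_n$.
\end{thm}

A change of unknown due to Li \cite{li}, which we center at $Q_n$, turns \eqref{maineq} into a semilinear equation $u_{tt}-u_{rr}+2r^{-2}u=F(r,u)$. At the level of the energy one has
\begin{equation}\label{gdef}
|\partial_uF|\les g(r):=\min(r^{-3/2},r^{-3}).
\end{equation}
This coefficient is too singular for the energy estimate and Hardy's inequality. Cho and Lee \cite{cl} met a similar obstruction for the inhomogeneous NLS. They removed it by carrying out the local theory and the compactness argument in a scaling invariant Strichartz space with a power weight. We apply their idea with the norm
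\[
\|u\|_{S_w(I)}=\|r^{-1}u\|_{L_r^\infty L_I^2},
\]
in which the order of integration is reversed as in \cite{bg}.

Two more ingredients give the global bound. First, $Q_n$ is nondegenerate for every $n$, which we deduce from a convexity property of the static equation. Second, a solution that neither emits nor receives radiation is static. Rigidity statements of this kind originate in the channel of energy method of Duyckaerts, Kenig and Merle \cite{dkm}; see also \cite{kls,cdkm}.

We turn to the rate of convergence. For this we assume that
\begin{equation}\label{loc}
\Big|\partial_r\psi_0+\frac2r(\psi_0-n\pi)\Big|+|\psi_1|\les r^{-7}\quad\mbox{for large }r.
\end{equation}
This holds if the data coincide with $(Q_n,0)$ or with $(n\pi,0)$ for large $r$. Let $\zeta_n$ be the solution of the static equation linearized at $Q_n$ such that $\zeta_n(0)=0$ and $\zeta_n(r)/r\to1$ as $r\to\infty$. It exists and is positive by Theorem \ref{static}.

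\begin{thm}\label{tail}
Let $(\psi_0,\psi_1)\in\EE_n$ satisfy \eqref{loc}. Then the limit
\[
\mathcal R(\eta)=\lim_{r\to\infty}r\big(\psi(\eta+r,r)-n\pi\big)
\]
exists and belongs to $L^3(\R)$. For large $t$ and $r\le t/2$ we have $|\psi(t,r)-Q_n(r)|\les(1+r)t^{-5}$. Moreover, for every $r>0$,
\begin{equation}\label{taillaw}
\lim_{t\to+\infty}t^5\big(\psi(t,r)-Q_n(r)\big)=-\frac{64}9\,\zeta_n(r)\int_\R\mathcal R(\eta)^3\,d\eta.
\end{equation}
\end{thm}

No smallness or additional smoothness is assumed. The exponent and the cubic form of the coefficient were found in \cite{bcr} by formal perturbation theory. A general rigorous theory of such tails, for solutions already known to decay, is given in \cite{lo}. The rate $t^{-5}$ is exact whenever the integral in \eqref{taillaw} is nonzero; we do not study for which data it vanishes.

\medskip
\noindent\textbf{Notations.}

\noindent$\bullet$ We fix $n$ and write $Q=Q_n$. Lebesgue spaces in $r$ are taken on $(0,\infty)$ with the measure $dr$. We set $N(I)=L_r^1L_I^2$, $G^*(r)=\sup_t|G(t,r)|$ and $\jb x=(1+x^2)^{1/2}$.

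\noindent$\bullet$ We write $Lu=u_{tt}-u_{rr}+2r^{-2}u$. Solutions of $Lu=0$ are called free waves. The space $\HH$ is the completion of $C_c^\infty(0,\infty)^2$ under
\[
\|(u_0,u_1)\|_\HH^2=\int_0^\infty\big(|u_0'|^2+2r^{-2}u_0^2+u_1^2\big)dr.
\]
Note that $|u_0(r)|\le r^{1/2}\|(u_0,u_1)\|_\HH$.

\noindent$\bullet$ $X\les Y$ means $X\le CY$, where $C$ may depend on $n$ and on a bound for the energy. In Theorem \ref{tail} and its proof it may depend on the solution.

\section{Local theory}
In this section we reduce \eqref{maineq} to a semilinear equation and solve it in the energy space.

\subsection{Preliminaries}
Set
\[
V(r,y)=\frac{3\sin^2y}{r^2}+\frac{r^2\sin^2y}{m(r,y)^4}.
\]
Then
\begin{equation}\label{Vbound}
0\le V\le4r^{-2}\sin^2y,\qquad|\partial_yV|\le8r^{-2}|\sin y|.
\end{equation}
The following substitution and cancellation are essentially those of \cite{li}.

\begin{lem}\label{subst}
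Let $P$ be a static solution on $(0,\infty)$, and define
\begin{equation}\label{udef}
u=\int_{P(r)}^\psi m(r,y)\,dy,\qquad F(r,u)=\int_{P(r)}^\psi V(r,y)m(r,y)\,dy.
\end{equation}
Then $\partial_uF=V(r,\psi)$, and the left side of \eqref{maineq} equals $m(r,\psi)\big(Lu-F(r,u)\big)$.
\end{lem}

\begin{proof}
For fixed $r$ the map $\psi\mapsto u$ is a diffeomorphism of $\R$, so $F$ is well defined. Put $z=\int_0^\psi m\,dy$ and $s=\sin^2\psi$. By the chain rule the left side of \eqref{maineq} is $m(z_{tt}-z_{rr}+\mathcal N(r,\psi))$, where
\[
\mathcal N(r,\psi)=\frac{(r^2+s)\sin2\psi}{r^2m}+\int_0^\psi\frac{2\sin^2y}{m(r,y)^3}\,dy.
\]
Differentiating, we find
\begin{align*}
\frac{\partial_\psi\mathcal N}m&=\frac{2(1-2s)(r^2+s)(r^2+2s)+4s^2(1-s)+2r^2s}{r^2m^4}\\
&=\frac2{r^2}-\frac{4s(r^4+3r^2s+3s^2)}{r^2m^4}=\frac2{r^2}-V.
\end{align*}
Hence $\mathcal N(r,\psi)-\mathcal N(r,P)=2r^{-2}u-F$. Now subtract the equation for $P$.
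\end{proof}

The two equations remain equivalent for $\psi\in H^1_{loc}\cap L^\infty_{loc}$. Indeed, both can be tested against compactly supported functions in $H^1\cap L^\infty$, and multiplication by $m$ is a bijection of this class. In particular, static solutions are smooth for $r>0$.

We will use a standard fact about the equation
\begin{equation}\label{ode}
-z''+2r^{-2}z=W(r)z.
\end{equation}
If $rW$ is integrable near $0$ (or near $\infty$), then \eqref{ode} has two solutions asymptotic there to $r^2$ and $r^{-1}$, and these asymptotics can be differentiated once \cite[Ch.~XI, \S9]{hart}.

\begin{lem}\label{ends}
$(i)$ If $\vec\psi\in\EE_n$, then $|\psi|\les r^{1/4}$ for $r\le1$ and $|\psi-n\pi|\les r^{-1/2}$ for $r\ge1$.

$(ii)$ Let $P$ be a nonconstant static solution in $\EE_n$. Then there are $c_0,c_1\ne0$ such that $P'(r)\to c_0$ as $r\to0$ and, as $r\to\infty$,
\[
P-n\pi=c_1r^{-2}+O(r^{-6}),\qquad P'+\frac2r(P-n\pi)=O(r^{-7}).
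\]
\end{lem}

\begin{proof}
The integrals of $r^{-1}|\sin\psi|^3|\psi_r|$ and of $r|\sin\psi||\psi_r|$ are at most $E$. Thus
\[
\Big|\int_0^{\psi(r)}|\sin y|^3dy\Big|\le Er,\qquad\Big|\int_{n\pi}^{\psi(r)}|\sin y|\,dy\Big|\le\frac Er,
\]
and $(i)$ follows.

Apply Lemma \ref{subst} with the reference solution $0$. By $(i)$ and \eqref{Vbound}, $z=\int_0^Pm\,dy$ solves \eqref{ode} with $W=O(r^{-3/2})$ near $0$. Since $z(0)=0$, both $z/r^2$ and $z'/r$ have nonzero limits at $0$. From
\[
\frac z{r^2}=\int_0^{P/r}\frac{m(r,ry)}r\,dy,\qquad\frac{z'}r=\frac mrP'+\int_0^{P/r}\frac r{m(r,ry)}\,dy,
\]
we see first that $P/r$ has a nonzero limit, and then that $P'$ has a limit. The two limits agree.

Similarly, $z=\int_{n\pi}^Pm\,dy=O(r^{1/2})$ solves \eqref{ode} with $W=O(r^{-3})$ near $\infty$. So $rz\to c_1\ne0$, $P-n\pi=O(r^{-2})$, and in fact $W=O(r^{-6})$. The function
\begin{equation}\label{adef}
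a=z'+\frac zr=mP'+\int_{n\pi}^P\Big(\frac rm+\frac mr\Big)dy
\end{equation}
satisfies $r(a/r)'=-Wz=O(r^{-7})$, whence $a=O(r^{-6})$. Since $m=r(1+O(r^{-6}))$ in \eqref{adef}, the last estimate in $(ii)$ follows. Integrating it gives the expansion of $P$.
\end{proof}

From now on $u$ and $F$ are given by \eqref{udef} with $P=Q$, so that \eqref{maineq} becomes
\begin{equation}\label{ueq}
Lu=F(r,u).
\end{equation}
We write $V_Q(r)=V(r,Q(r))$. By Lemma \ref{ends}, $0\le V_Q\les\jb r^{-6}$ and $|Q'|\les\jb r^{-3}$.

\begin{lem}\label{nonlin}
The map $\vec\psi\mapsto\vec u=(u,u_t)$ is a bijection from $\EE_n$ onto $\HH$, under which sets of bounded energy correspond to bounded sets. If $|u|\le Ar^{1/2}$, then
\begin{equation}\label{Fbound}
0\le\partial_uF\le C(A)g(r),\qquad|\partial_u^2F|\le\frac{8|\sin\psi|}{r^2m}\le\frac6{r^2}.
\end{equation}
Moreover, with $\mathcal F(r,u)=\int_0^uF(r,v)\,dv$,
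\begin{equation}\label{energy}
E(\vec\psi)=E(Q,0)+\frac12\|\vec u\|_\HH^2-\int_0^\infty\mathcal F(r,u)\,dr.
\end{equation}
\end{lem}

\begin{proof}
Since $|\partial_ym|\le\sqrt2$ and $\partial_rm=r/m=1+O(\jb r^{-2})$, we have
\begin{equation}\label{deriv}
u_t=m\psi_t,\qquad u_r=m(\psi-Q)_r+\big(1+O(\jb r^{-2})\big)(\psi-Q).
\end{equation}
Since $m\ge\max(r,\sqrt2|\sin y|)$, we also have
\begin{equation}\label{point}
|\psi-Q|\le\frac{|u|}r,\qquad|\sin^2\psi-\sin^2Q|\le2\Big|\int_Q^\psi|\sin y|\,dy\Big|\le\sqrt2|u|.
\end{equation}
If $\vec\psi\in\EE_n$, then $\|\psi-Q\|_{L^2}\les1$ by Lemma \ref{ends} and the bound on $\int\sin^2\psi\,dr$. As $u(0)=0$, \eqref{deriv} and Hardy's inequality bound $\vec u$ in $\HH$. Conversely, let $\vec u\in\HH$. Then \eqref{point} gives the boundary values of $\psi$ and bounds $\sin\psi$ and $r^{-1}\sin^2\psi$ in $L^2$. The remaining part of the energy is bounded by \eqref{deriv}.

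If $|u|\le Ar^{1/2}$, then \eqref{point} gives $\sin^2\psi\le C(A)\min(r^{1/2},r^{-1})$. So \eqref{Fbound} follows from \eqref{Vbound}.

The kinetic terms in \eqref{energy} agree. For $u\in C_c^\infty(0,\infty)$ let $\psi_\lambda$ correspond to $\lambda u$. Then $\partial_\lambda\psi_\lambda=u/m$, and Lemma \ref{subst} yields
\[
\frac d{d\lambda}E(\psi_\lambda,0)=\int_0^\infty\big(-\lambda u''+2\lambda r^{-2}u-F(r,\lambda u)\big)u\,dr.
\]
Integrating over $0\le\lambda\le1$ proves \eqref{energy} for such $u$. Both sides are continuous on $\HH$ by \eqref{Fbound}, \eqref{deriv}, \eqref{point} and dominated convergence.
\end{proof}

\subsection{Weighted Strichartz estimate}
We use an explicit form of the translation representation of Lax and Phillips \cite{lp}. The operators
\[
\T f(r)=f(r)-\int_r^\infty\frac{f(\rho)}\rho\,d\rho,\qquad\T^*f(r)=f(r)-\frac1r\int_0^rf(\rho)\,d\rho
\]
are unitary on $L^2$, since their Mellin multipliers have modulus one. Given $\vec u\in\HH$, extend $\alpha=u_r+u/r$ to an odd function on $\R$, extend $\beta=\T u_t$ to an even function, and set $\chi=\beta-\alpha$. Then $\vec u\mapsto\chi$ maps $\HH$ onto $L^2(\R)$, and $\|\chi\|_{L^2}^2=2\|\vec u\|_\HH^2$. The inverse is given by
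\begin{equation}\label{inverse}
u(r)=-\frac1{2r}\int_{-r}^rx\chi(x)\,dx,\qquad u_t=\T^*\beta.
\end{equation}
We also define the retarded operator
\[
\KK G(t,r)=\int_0^\infty\!\!\int_{|r-\rho|}^{r+\rho}K(\tau,r,\rho)\,G(t-\tau,\rho)\,d\tau d\rho,\qquad K=\frac{r^2+\rho^2-\tau^2}{4r\rho}.
\]
On the domain of integration $|K|\le\frac12$. Hence
\begin{equation}\label{Kbound}
|\KK G(t,r)|\le\int_0^\infty\min(r,\rho)G^*(\rho)\,d\rho,\qquad\|\KK G\|_{S_w(\R)}\le\|G\|_{N(\R)}.
\end{equation}

\begin{lem}\label{stri}
Let $I$ be an interval containing $0$.

$(i)$ Let $\vec u:I\to\HH$ be weakly continuous and $G\in L^1_{t,loc}L^1_r$. Then $Lu=G$ if and only if
\begin{equation}\label{transport}
(\partial_t+\partial_x)\chi=\T G(t,|x|)\quad\mbox{on }I\times\R.
\end{equation}
In this case $u=u^0+\KK(1_{t>0}G)$ for $t\ge0$, where $u^0$ is the free wave with data $\vec u(0)$.

$(ii)$ If $G\in N(I)$, then for any data in $\HH$ there is a solution $\vec u\in C(I;\HH)$, and
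\[
\|\vec u\|_{L_I^\infty\HH}+\|u\|_{S_w(I)}+\|u_t\|_{L_r^\infty L_I^2}\le C\big(\|\vec u(0)\|_\HH+\|G\|_{N(I)}\big).
\]
Moreover $\|\vec u(t)\|_\HH^2-\|\vec u(0)\|_\HH^2=2\int_0^t\!\int Gu_t\,drdt'$.
\end{lem}

\begin{proof}
All pairings below are in $L^2(0,\infty)$. If $\vp\in C_c^\infty(\R)$ is odd, then $\vp'-\vp/r=\T^*\vp'$, and so
\[
\frac d{dt}\jb{\alpha,\vp}=-\jb{u_t,\T^*\vp'}=-\jb{\beta,\vp'}.
\]
If $\vp$ is even, then $f=\T^*\vp\in H_0^1(0,\infty)$ and $f'+f/r=\vp'$. Testing $Lu=G$ with $f$ gives
\[
\frac d{dt}\jb{\beta,\vp}=-\jb{\alpha,\vp'}+\jb{\T G,\vp}.
\]
Thus $\alpha_t=\beta_x$ and $\beta_t=\alpha_x+\T G(t,|x|)$, which is \eqref{transport}. Every element of $C_c^\infty(0,\infty)$ has the form $\T^*\vp'$ with $\vp$ odd, and the form $\T^*\vp$ with $\vp$ even. So the computation can be reversed.

The solution of \eqref{transport} is
\begin{equation}\label{chi}
\chi(t,x)=\chi(0,x-t)+\int_{x-t}^x\T G(t-x+y,|y|)\,dy.
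\end{equation}
By \eqref{inverse}, the kernel of the Duhamel term at time lag $\tau>0$ is
\[
-\frac1{2r}\int_{-r}^rx\Big(\delta(|x-\tau|-\rho)-\frac1\rho1_{|x-\tau|<\rho}\Big)dx.
\]
This equals $K$ for $|r-\rho|<\tau<r+\rho$ and vanishes otherwise, which proves $(i)$.

We have $\|\T G\|_{N(I)}\le2\|G\|_{N(I)}$. Minkowski's inequality in \eqref{chi} therefore bounds $\chi$ in both $L_I^\infty L_x^2$ and $L_x^\infty L_I^2$, and on small intervals it gives continuity in $L^2_x$. The estimate in $(ii)$ now follows from \eqref{inverse}. The identity follows by integrating $(\partial_t+\partial_x)\chi^2=2\chi\T G$ and using Fubini's theorem.
\end{proof}

\subsection{Well-posedness}
\begin{prop}\label{gwp}
For any data in $\HH$, the equation \eqref{ueq} has a solution $\vec u\in C(\R;\HH)$, which is unique among weakly continuous solutions. The energy is conserved, $\sup_t\|\vec u(t)\|_\HH\les1$, and $\|u\|_{S_w(I)}\les1$ whenever $|I|\le1$.
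\end{prop}

\begin{proof}
Write $\|v\|_{X(I)}=\|\vec v\|_{L_I^\infty\HH}+\|v\|_{S_w(I)}$. Then
\[
\|v(\cdot,r)\|_{L_I^2}\le\min(r,|I|^{1/2}r^{1/2})\|v\|_{X(I)}\le|I|^{1/4}r^{3/4}\|v\|_{X(I)}.
\]
Since $r^{3/4}g\in L^1$, we get from \eqref{Fbound}, on the ball of radius $A$ in $X(I)$,
\[
\|F(r,u)-F(r,v)\|_{N(I)}\le C(A)|I|^{1/4}\|u-v\|_{X(I)}.
\]
By Lemma \ref{stri} and the contraction principle there is a solution on an interval whose length depends only on the norm of the data. It depends continuously on the data. As $Fu_t$ is integrable in $(t,r)$, Lemma \ref{stri}$(ii)$ shows that \eqref{energy} is conserved. By Lemma \ref{nonlin} the norm in $\HH$ stays bounded, and we can iterate.

Let $u,v$ be weakly continuous solutions on $[0,T]$ with the same data. Their nonlinear terms lie in $L_t^\infty L_r^1$, because $|F|\le V_Q|u|+3r^{-2}u^2$. So Lemma \ref{stri}$(i)$ applies, and $D=\sup r^{-1/2}|u-v|<\infty$ satisfies
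\[
D\les D\sup_rr^{-1/2}\int_0^\infty\min(r,\rho,T)g(\rho)\rho^{1/2}\,d\rho\les T^{1/4}D.
\]
Thus $D=0$ for small $T$, and uniqueness follows.
\end{proof}

\begin{rem}[Radiation fields]\rm
Let $\vec u:\R\to\HH$ be bounded and weakly continuous, and let $Lu=G\in L^\infty_tL^1_r$ with $|G|\les g|u|$. Then $G^*\les r^{-5/2}$ for $r\ge1$. By \eqref{chi} the limits $\chi_\pm(y)=\lim_{t\to\pm\infty}\chi(t,y+t)$ exist a.e. and weakly in $L^2(\R)$, and
\begin{equation}\label{rad}
|\chi(t,x)-\chi_\pm(x-t)|\le2\int_{|x|}^\infty G^*(\rho)\,d\rho\qquad\mbox{for }\pm x>0.
\end{equation}
Let $u_\pm$ be the free waves represented by $\chi_\pm(x-t)$. Sending the initial time to $-\infty$ in Lemma \ref{stri}$(i)$ and using \eqref{Kbound}, we obtain
\begin{equation}\label{retarded}
u=u_-+\KK G.
\end{equation}
\end{rem}

\section{Static solutions}
In this section we prove the properties of $Q$ that the global theory requires.

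\begin{thm}\label{static}
$(i)$ $Q$ is the only static solution in $\EE_n$.

$(ii)$ The equation $-\phi''+2r^{-2}\phi=V_Q\phi$ has a positive solution $\phi_n$ such that $\phi_n=O(r^2)$ at $0$ and $\phi_n/r^2\to1$ at $\infty$. In particular, it has no nonzero bounded solution.
\end{thm}

By Lemma \ref{subst}, the function in Theorem \ref{tail} is $\zeta_n=\phi_n/m(r,Q)$. For part $(i)$ see \cite{mt}, and for the case $n=1$ of part $(ii)$ see \cite{cdss}. We prove both parts, for all $n$, by one computation.

\subsection{Positivity of the pressure}
For a static solution $P$ we write $s=\sin^2P$ and
\[
\Pi=\frac12m^2P'^2-s-\frac{s^2}{2r^2}.
\]
The static equation gives
\begin{equation}\label{press}
\Pi'=-rP'^2+\frac{s^2}{r^3}=-\frac{2r}{m^2}\Pi+\frac{2s(s^2-r^4)}{r^3m^2}.
\end{equation}

\begin{lem}\label{positive}
If $P$ is a nonconstant static solution in $\EE_n$, then $\Pi>0$ on $(0,\infty)$. Consequently $n\ge1$ and $P'>0$.
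\end{lem}

\begin{proof}
By Lemma \ref{ends}, $\Pi=O(r^2)$ at $0$ and $r^4\Pi\to c_1^2>0$ at $\infty$. At any point where $s=r^2$ and $\Pi\le0$ we have $|P'|\le1$, and therefore
\begin{equation}\label{cross}
(|\sin P|-r)'\le|\cos P|-1<0.
\end{equation}

Suppose that $\Pi$ has a zero, and let $r_0$ be the largest one. Then $s(r_0)\ne0$, since otherwise $P'(r_0)=0$ and $P$ is constant. As $\Pi'(r_0)\ge0$, \eqref{press} gives $s(r_0)\ge r_0^2$. Using \eqref{cross} in the case of equality, we find a maximal interval $(r_1,r_0)$ on which $s>r^2$.

Let $\mu(r)=\exp(-\int_r^{r_0}2\rho m^{-2}d\rho)\le1$. By \eqref{press}, $\mu\Pi$ is strictly increasing on $(r_1,r_0)$. Hence $\Pi\le\mu\Pi\le-c<0$ near $r_1$. This excludes $r_1=0$. If $r_1>0$, then $s(r_1)=r_1^2$, and \eqref{cross} contradicts $s>r^2$ to the right of $r_1$.

Thus $\Pi>0$. In particular $P'$ never vanishes, which gives the last assertion.
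\end{proof}

\subsection{Proof of Theorem \ref{static}}
For $n=0$ the theorem follows from Lemma \ref{positive}, with $\phi_0=r^2$. Let $n\ge1$. By Lemma \ref{positive} we may take $q=P(r)\in(0,n\pi)$ as the independent variable. With $s=\sin^2q$, define
\[
\hh(q,r,\Pi)=\Big((r^2+2s)\Big(2\Pi+2s+\frac{s^2}{r^2}\Big)\Big)^{1/2},\qquad r,\Pi>0.
\]
Along a solution $\hh=m^2P'$, and \eqref{press} gives
\begin{equation}\label{ham}
\frac{dr}{dq}=\hh_\Pi,\qquad\frac{d\Pi}{dq}=-\hh_r.
\end{equation}
Clearly $\hh_{\Pi\Pi}<0$. We also have $\hh^2=ar^2+b+cr^{-2}$ with $a=2(\Pi+s)$, $b=4\Pi s+5s^2$ and $c=2s^3$. Hence
\[
\hh^3\hh_{rr}=ab+6acr^{-2}+3bcr^{-4}+2c^2r^{-6}\ge0,
\]
with strict inequality for $q\notin\pi\mathbb Z$.

Take two static solutions in $\EE_n$, and let $\delta r$, $\delta\Pi$ be the differences of the corresponding functions of $q$. When we differentiate their product using \eqref{ham}, the mixed derivatives of $\hh$ cancel. We get
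\begin{equation}\label{mono}
\frac d{dq}(\delta r\,\delta\Pi)=\overline{\hh_{\Pi\Pi}}\,(\delta\Pi)^2-\overline{\hh_{rr}}\,(\delta r)^2\le0,
\end{equation}
where the bar denotes the average over the segment joining the two points $(r,\Pi)$. By Lemma \ref{ends}, $\delta r\,\delta\Pi$ is $O(q^3)$ at $q=0$ and $O((n\pi-q)^{3/2})$ at $q=n\pi$. So \eqref{mono} vanishes identically, and $\delta r=0$. This proves $(i)$.

Now let $\phi$ be the solution of the equation in $(ii)$ that is asymptotic to $r^2$ at $0$. Then $\zeta=\phi/m(r,Q)$ solves the linearized static equation. The corresponding variations at fixed $q$ are
\[
\delta r=-\frac\zeta{Q'},\qquad\delta\Pi=m^2Q'\zeta'+\sin2Q\,\Big(Q'^2-1-\frac s{r^2}\Big)\zeta+\Pi'\delta r.
\]
They solve the linearization of \eqref{ham}, so \eqref{mono} holds without bars. The product $\delta r\,\delta\Pi$ is $O(r^3)$ at $0$. It is strictly decreasing, because the zeros of $\phi$ are isolated. Hence it is negative for $r>0$, and $\phi$ has no zero.

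If $\phi$ were asymptotic to a multiple of $r^{-1}$ at $\infty$, we would have $\delta r=O(r)$ and $\delta\Pi=O(r^{-4})$ there. The product would then tend to $0$, which is impossible. So $\phi/r^2$ has a positive limit, and $(ii)$ follows. \qed

\subsection{Weighted estimate for the linearized flow}
Let $\theta_T(t)=\jb{t/T}^{-1}$. We have $\|\theta_T-\theta_T(\cdot-\tau)\|_{L^2}\le C|\tau|T^{-1/2}$ and $(r+\rho)\min(r,\rho)\le2r\rho$. Minkowski's inequality therefore gives
\begin{equation}\label{comm}
\|\theta_T\KK G-\KK(\theta_TG)\|_{S_w(\R)}\le CT^{-1/2}\int_0^\infty\rho\,G^*(\rho)\,d\rho.
\end{equation}

\begin{prop}\label{linear}
Suppose that $v=h+\KK(V_Qv)$ on $\R\times(0,\infty)$.

$(i)$ If $V_Q^{1/2}v\in L^2_{t,r}$, then $\|v\|_{S_w(\R)}\le C(n)\|h\|_{S_w(\R)}$.

$(ii)$ If $h=0$ and $|v|\le C\jb r^2$, then $v=0$.
\end{prop}

\begin{proof}
We use Kato's factorization of the potential \cite{kato}. For $k\in\R$ put
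\[
\widehat K(k,r,\rho)=\int_{|r-\rho|}^{r+\rho}e^{-ik\tau}K\,d\tau,
\]
and let $B(k)$ be the operator on $L^2$ with kernel $V_Q^{1/2}(r)\widehat K(k,r,\rho)V_Q^{1/2}(\rho)$. Since $|\widehat K|\le\min(r,\rho)$, it is Hilbert--Schmidt and continuous in $k$. By the Riemann--Lebesgue lemma it tends to $0$ as $|k|\to\infty$.

We claim that $1-B(k)$ is injective. If $f=B(k)f$, then $f=V_Q^{1/2}y$, where
\[
y(r)=\int_0^\infty\widehat K(k,r,\rho)V_Q^{1/2}f\,d\rho=O(\min(r,1)).
\]
As $e^{ikt}y=\KK(e^{ikt}V_Qy)$, we have $-y''+(2r^{-2}-V_Q)y=k^2y$. For $k=0$, Theorem \ref{static} gives $y=0$. Let $k\ne0$. Substituting $\tau=r+\sigma$ and using dominated convergence, we see that $e^{ikr}y(r)$ has a limit $c$ as $r\to\infty$. Since $y(0)=0$, the function $y$ is a multiple of a real solution, so $c=0$. The potential $2r^{-2}-V_Q$ is integrable at $\infty$, and hence $y\to0$ implies $y=0$. This proves the claim.

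Thus $(1-B(k))^{-1}$ is bounded uniformly in $k\in\R$. By Plancherel's theorem in $t$,
\[
\|V_Q^{1/2}v\|_{L^2_{t,r}}\les\|V_Q^{1/2}h\|_{L^2_{t,r}}\les\|h\|_{S_w(\R)}.
\]
The left side controls $\|V_Qv\|_{N(\R)}$, so $(i)$ follows from \eqref{Kbound}. For $(ii)$ we apply $(i)$ to $\theta_Tv$. By \eqref{comm} we get $\|\theta_Tv\|_{S_w(\R)}\le CT^{-1/2}$, and we let $T\to\infty$.
\end{proof}

\section{Proof of the main theorems}
In this section $u$ is a global solution given by Proposition \ref{gwp}. We write $F(r,u)=Wu$ with $W=W(t,r)$. By \eqref{Fbound},
\begin{equation}\label{Wbound}
|W|\les g,\qquad|W-V_Q|\les\min(g,r^{-2}|u|).
\end{equation}

\subsection{Rigidity}
\begin{prop}\label{rigidity}
If $\chi_+=\chi_-=0$, then $u=0$.
\end{prop}

\begin{proof}
Let $v$ denote either $u$ or $u(\cdot+t_0)-u$, where $t_0\in\R$. Then $|Lv|\les g|v|$, and the radiation fields of $v$ vanish. With $\alpha=r^{-1}(rv)_r$, the estimate \eqref{rad} gives
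\begin{equation}\label{alpha}
|\alpha(t,r)|\les\int_r^\infty g(\rho)v^*(\rho)\,d\rho.
\end{equation}
Consider $r\ge1$. Inserting $v^*\les r^{1/2}$ and integrating from $r=1$, we get $v^*\les r^{-1/2}$. Inserting this bound, we get $\alpha=O(r^{-5/2})$. Hence
\[
rv(t,r)=M(t)+O(r^{-1/2})
\]
uniformly in $t$, with $M$ bounded. Now $rv_{tt}=r\alpha_r-\alpha+rLv$. We integrate this against $R^{-1}\vp(r/R)$, where $\vp\in C_c^\infty(1,2)$ has integral one, and let $R\to\infty$. The result is $M''=0$ in distributions. So $M$ is constant.

Applying this to $u$, we see that $M=0$ for $v=u(\cdot+t_0)-u$. For this $v$ we can integrate \eqref{alpha} from infinity:
\[
rv^*(r)\les\int_r^\infty\rho g(\rho)\cdot\rho v^*(\rho)\,d\rho\qquad\mbox{for all }r>0.
\]
Since $rv^*$ is bounded and $\rho g\in L^1$, Gronwall's inequality yields $v=0$. As $t_0$ is arbitrary, $\psi$ is static. By Theorem \ref{static}, $\psi=Q$.
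\end{proof}

\subsection{Concentration times}
For $\delta>0$ let
\[
\mathcal B_\delta=\Big\{t\in\R:\sup_{r\le1/\delta}|u(t,r)|>\delta\Big\}.
\]

\begin{lem}\label{times}
If $\sup_t\|\vec u(t)\|_\HH\le A$, then $\mathcal B_\delta$ is covered by $J=J(n,A,\delta)$ intervals of length one.
\end{lem}

\begin{proof}
We claim that there is $\ell=\ell(n,A,\delta)$ such that
\[
\int_{|y+t_0|\le\ell}(\chi_+^2+\chi_-^2)\,dy\ge\frac1\ell\qquad\mbox{for all }t_0\in\mathcal B_\delta.
\]
Otherwise, after time translations, there are solutions $u_k$ bounded by $A$, with $0\in\mathcal B_\delta$, whose radiation fields tend to $0$ in $L^2_{loc}$. The $u_k$ are uniformly H\"older continuous of order $\frac12$, and $\partial_t^2u_k$ is bounded in $L_t^\infty H^{-1}_{loc}$. Along a subsequence, $u_k\to u_\infty$ locally uniformly on $\R\times[0,\infty)$ and $\vec u_k(t)\rightharpoonup\vec u_\infty(t)$ for every $t$. The limit is a nonzero weakly continuous solution of \eqref{ueq}. Passing to the limit in \eqref{rad} gives $|\chi_\infty(t,x)|\les|x|^{-3/2}$ for $|x|\ge1$. So its radiation fields vanish, which contradicts Proposition \ref{rigidity}.

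Since $\|\chi_\pm\|_{L^2}^2\le2A^2$, a $2\ell$-separated subset of $\mathcal B_\delta$ has at most $4A^2\ell$ points. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{mainresult}}
Existence, uniqueness and conservation of energy follow from Lemma \ref{nonlin} and Proposition \ref{gwp}. The proposition also shows that $\theta_Tu\in S_w(\R)$. By \eqref{retarded}, $\theta_Tu=h+\KK(V_Q\theta_Tu)$ with
\[
h=\theta_Tu_-+\KK\big((W-V_Q)\theta_Tu\big)+\big(\theta_T\KK F-\KK(\theta_TF)\big).
\]
The first term is bounded in $S_w(\R)$ by Lemma \ref{stri}. For $T\ge1$ the last term is bounded by \eqref{comm}, since $r^{3/2}g\in L^1$. For $t\notin\mathcal B_\delta$ we have $|W-V_Q|\les\min(g,\delta r^{-2})$, by \eqref{Wbound} and because $g\le\delta r^{-2}$ for $r\ge1/\delta$. On each of the $J$ intervals covering $\mathcal B_\delta$ we have $\|gu\|_{N(I)}\les1$. Hence Proposition \ref{linear} gives
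\[
\|\theta_Tu\|_{S_w(\R)}\les1+J+\|\theta_Tu\|_{S_w(\R)}\int_0^\infty r\min(g,\delta r^{-2})\,dr.
\]
The integral tends to $0$ with $\delta$. We fix $\delta=\delta(n,E_0)$ so that the last term can be absorbed, and let $T\to\infty$. This yields $\|u\|_{S_w(\R)}\le C(n,E_0)$, which implies \eqref{stbound} by \eqref{point}.

It follows that $F\in N(\R)$, so $\|1_{|t|>T}F\|_{N(\R)}\to0$ by dominated convergence. By \eqref{chi},
\[
\|\vec u(t)-\vec u_\pm(t)\|_\HH\to0\qquad\mbox{as }t\to\pm\infty.
\]
By \eqref{inverse} and Hardy's inequality, for every $R$,
\begin{equation}\label{localdecay}
\int_0^R(u_t^2+u_r^2+r^{-2}u^2)\,dr\les\int_{-R}^R\chi(t,x)^2dx\to0\qquad\mbox{as }|t|\to\infty.
\end{equation}
Finally, put $\widetilde u=r(\psi-Q)$. From \eqref{deriv} and \eqref{point},
\[
|\partial_{t,r}(\widetilde u-u)|\les\jb r^{-2}\big(|u_t|+|u_r|+r^{-1}|u|\big).
\]
The right side tends to $0$ in $L^2$ by \eqref{localdecay}. The functions $\psi_\pm=u_\pm/r$ solve \eqref{lineq}, and Hardy's inequality gives \eqref{scat}. \qed

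\subsection{Proof of Theorem \ref{tail}}
We use pointwise weights of the type introduced by John \cite{john}. Let $\nu(\eta)=\jb\eta^{-7/4}$ for $\eta\ge0$ and $\nu(\eta)=\jb\eta^{-1}$ for $\eta<0$. Set
\begin{align*}
\Omega_1&=\{t\ge0\},&W_1&=W,&\Theta_1&=(r^{1/2}+r)\jb{t+r}^{-1}\nu(t-r),\\
\Omega_2&=\{t\ge2r\},&W_2&=V_Q,&\Theta_2&=(r^{1/2}+r^2)\jb t^{-5}.
\end{align*}
Since $\jb{t+r}\les\jb r\jb{t-r}$, we have
\begin{equation}\label{lowerweight}
\min(r,1)^{1/2}\jb{t-r}^{-11/4}\les\Theta_1.
\end{equation}

\begin{lem}\label{decay}
Let $j=1$ or $2$. If $u=h+\KK(1_{\Omega_j}W_ju)$ and $|h|\les\Theta_j$ on $\Omega_j$, then $|u|\les\Theta_j$ on $\Omega_j$.
\end{lem}

\begin{proof}
Let $|\KK|$ be the operator obtained by replacing $K$ with $\frac12$, and let $\omega(r)=\max(r,r^{-1})^{1/10}$. We first show that
\begin{equation}\label{john}
|\KK|\big(1_{\Omega_j}\omega|W_j|\Theta\big)\les\Theta\quad\mbox{on }\Omega_j,\qquad\mbox{for }\Theta=\Theta_j\mbox{ and }\Theta=r^{1/2}.
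\end{equation}
For $\Theta=r^{1/2}$ this follows from $\min(r,\rho)\le(r\rho)^{1/2}$ and $\rho\omega g\in L^1$. For the other weights, note that a source point $(\sigma,\rho)$ with $\sigma=t-\tau\ge0$ satisfies
\[
|t-r|<\xi:=\sigma+\rho<t+r.
\]
If $j=2$, this forces $\sigma\ge t/3$, and \eqref{john} follows in the same way from $V_Q\les\jb\rho^{-6}$.

Let $j=1$. If $\rho\le1$, then $\sigma=t-r+O(1)$. The contribution of this region is at most
\[
C\jb{t-r}^{-11/4}\int_0^1\min(r,\rho)\rho^{-11/10}d\rho\les\Theta_1,
\]
by \eqref{lowerweight}. For $\rho\ge1$ we integrate first with $\xi$ fixed, splitting at $\rho=\xi/4$. The contribution is at most
\[
C\int_{|t-r|}^{t+r}\int_{1\le\rho\le\xi}\frac{\nu(\xi-2\rho)}{\rho^{19/10}\jb\xi}\,d\rho d\xi\les\int_{|t-r|}^{t+r}\jb\xi^{-11/4}d\xi\les\frac{r\jb{t-r}^{-7/4}}{\jb{t+r}}.
\]
This proves \eqref{john}.

Let $\Theta^\ve=\Theta_j+\ve r^{1/2}$ and $M_\ve=\sup_{\Omega_j}|u|/\Theta^\ve<\infty$. Suppose that $M_\ve\to\infty$ as $\ve\to0$. By \eqref{john}, for every $R\geq 1$,
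\[
M_\ve\le C+CR^{-1/10}M_\ve+C\sup_{\Omega_j\cap\{1/R\le r\le R\}}|u|/\Theta^\ve.
\]
Fixing a large $R$, we find points $(t_\ve,r_\ve)$ with $1/R\le r_\ve\le R$ at which $|u|\gtrsim M_\ve\Theta^\ve$. Necessarily $t_\ve\to\infty$. Define
\[
v_\ve(t,r)=\frac{u(t_\ve+t,r)}{M_\ve\Theta^\ve(t_\ve,1)}.
\]
Then $|v_\ve(0,r_\ve)|\gtrsim1$. On each compact set $|v_\ve|\le C\jb r^2$ for small $\ve$, with $C$ independent of the set. Let $v$ be a weak-$*$ limit in $L^\infty_{loc}$ along a subsequence.

We pass to the limit in the integral equation. The term coming from $h$ tends to $0$. By \eqref{john}, the sources with $\rho\notin[1/R',R']$ contribute $O(R'^{-1/10})$ on compact sets, uniformly for small $\ve$. On $1/R'\le\rho\le R'$ the kernel has bounded support and depends continuously on $(t,r)$ in $L^1$. Moreover $W_j(t_\ve+\cdot,\cdot)\to V_Q$ locally uniformly, by \eqref{Wbound} and \eqref{localdecay}. Therefore $v_\ve\to\KK(V_Qv)$ locally uniformly on $\R\times(0,\infty)$. So $v=\KK(V_Qv)$ and $v\ne0$, which contradicts Proposition \ref{linear}$(ii)$. Hence $M_\ve$ is bounded, and we let $\ve\to0$.
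\end{proof}

The rest of the proof has three steps.

\medskip
\noindent\emph{Step 1: a first decay estimate.}
By \eqref{loc}, $\psi_0-n\pi=O(r^{-2})$ and $\psi_0'=O(r^{-3})$. Applying the identity \eqref{adef} to $\psi_0$ and to $Q$, we see that $u_r+u/r$ and $u_t$ are $O(r^{-6})$ at $t=0$. Thus $\chi_0=\chi(0,\cdot)\in L^2$ satisfies $\chi_0(y)=O(|y|^{-6})$ for large $|y|$. Also $\int\chi_0=2\int_0^\infty\T u_t(0)\,dr=0$, because $u_t(0)\in L^1$.

The free wave with these data is
\[
u^0(t,r)=-\frac1{2r}\int_{-r-t}^{r-t}(y+t)\chi_0(y)\,dy.
\]
For $r\le t$ it is $O(\min(r,1)^{1/2}\jb{t-r}^{-5})$. For $r\ge t$ it is $O(r^{1/2})$, and also $O(r^{-1}+\jb{t-r}^{-5})$ since $\int\chi_0=0$. Hence $|u^0|\les\Theta_1$. Lemma \ref{decay} with $j=1$ gives
\begin{equation}\label{first}
|u|\les\Theta_1\les\jb{t-r}^{-1}\qquad\mbox{for }t\ge0.
\end{equation}

We use the coordinates $\xi=t+r$ and $\eta=t-r$. Integrate the identity $(\partial_t-\partial_r)(u_t+u_r)=F-2r^{-2}u$ along a line $\xi=\mbox{const}$, starting from $t=0$, where $u_t+u_r=O(r^{-2})$. By \eqref{first},
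\begin{equation}\label{good}
|\partial_\xi u|\les\xi^{-2}\log\xi\qquad\mbox{in }\Omega_1\setminus\Omega_2,\mbox{ for large }\xi.
\end{equation}
So $u$ has a limit as $\xi\to\infty$ with $\eta$ fixed. By \eqref{udef} this limit is $\mathcal R(\eta)$, and $|\mathcal R|\les\jb\eta^{-1}$. Put $\kappa=-\frac{64}9\int\mathcal R^3d\eta$.

\medskip
\noindent\emph{Step 2: the wave zone.}
Let $h_0=u^0+\KK(1_{\Omega_1\setminus\Omega_2}F)$. We claim that
\begin{equation}\label{hzero}
|h_0|\les r\jb rt^{-5}\ \mbox{ in }\Omega_2\mbox{ for large }t,\qquad\lim_{t\to\infty}t^5h_0(t,r)=\kappa r^2.
\end{equation}
In this region $u^0=O(rt^{-6})$, so only the second term matters.

Let $c_1$ be the constant of Lemma \ref{ends} for $Q$, with $c_1=0$ if $n=0$. For $\rho\ge1$ and bounded $u$ we have $\psi-n\pi=u/\rho+c_1\rho^{-2}+O(\rho^{-3})$ and $V=4\rho^{-2}(\psi-n\pi)^2+O(\rho^{-6})$. Integrating $\partial_uF=V$, we obtain
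\[
F(\rho,u)=\rho Y+O(\rho^{-6}|u|),\qquad Y=\frac43\rho^{-5}u^3+4c_1\rho^{-6}u^2.
\]

Fix $(t,r)\in\Omega_2$ with $t$ large, and now let $(\xi,\eta)$ be the coordinates of the source point. The domain of integration is
\[
|\xi-t|<r,\qquad-\xi<\eta<\xi/3,
\]
and on it $\rho=(\xi-\eta)/2$ is comparable to $t$. By \eqref{first}, the remainder $O(\rho^{-6}|u|)$ and the region $|\eta|>t/6$ contribute $O(rt^{-6}\log t)$. With $x=\xi-t$, the kernel is $K=(r^2+x(t-\eta))/(4r\rho)$ and the area element is $\frac12dxd\eta$. After an integration by parts in $x$, the main part is
\[
\frac1{8r}\int_{|\eta|\le t/6}\int_{-r}^r\Big(r^2Y+\frac{r^2-x^2}2(t-\eta)\,\partial_\xi Y\Big)dxd\eta.
\]
By \eqref{first} and \eqref{good}, $\partial_\xi Y=-\frac{10}3\rho^{-6}u^3+O(t^{-7}\jb\eta^{-1}\log t)$. Up to an error $O(r^2t^{-6}\log^2t)$, the main part therefore equals
\[
\frac1{8r}\int_{|\eta|\le t/6}\int_{-r}^r\Big(\frac{4r^2}{3\rho^5}-\frac{5(r^2-x^2)(t-\eta)}{3\rho^6}\Big)u^3\,dxd\eta.
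\]
This is $O(r^2t^{-5})$. For fixed $r$ and $\eta$ we have $\rho/t\to\frac12$ and $u\to\mathcal R(\eta)$. By dominated convergence, the product of this integral with $t^5$ tends to
\[
\Big(\frac{32}3-\frac{160}9\Big)r^2\int_\R\mathcal R^3d\eta=\kappa r^2.
\]
This proves \eqref{hzero}.

\medskip
\noindent\emph{Step 3: the interior.}
Since $u$ is bounded, \eqref{Fbound} and \eqref{point} give $|F-V_Qu|\les r^{-2}\jb r^{-2}u^2$. By \eqref{first},
\begin{equation}\label{quad}
|F-V_Qu|\les r^{-1}\jb r^{-1}\jb t^{-11/2}\qquad\mbox{in }\Omega_2.
\end{equation}
Recall that a source point in $\Omega_2$ acting on $(t,r)\in\Omega_2$ has time at least $t/3$. Hence, in $\Omega_2$,
\begin{equation}\label{last}
u=h_0+O(r^{1/2}\jb t^{-11/2})+\KK(1_{\Omega_2}V_Qu).
\end{equation}
For bounded $t$ we have $h_0=O(r^{1/2})$ by \eqref{Kbound}. Together with \eqref{hzero}, this allows us to apply Lemma \ref{decay} with $j=2$. We get $|u|\les\Theta_2$ in $\Omega_2$.

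We improve this bound for $r\le1$ and large $t$ by means of $u=h_0+\KK(1_{\Omega_2}F)$. The sources with $\rho\ge1$ contribute $O(rt^{-5})$, by \eqref{quad} and $V_Q|u|\les\rho^{-4}t^{-5}$. For $\rho\le1$ we use $|F|\les\rho^{-3/2}|u|$ in \eqref{Kbound}. Starting from $|u|\les r^{1/2}t^{-5}$, this gives first $|u|\les r^{3/4}t^{-5}$ and then $|u|\les rt^{-5}$. By \eqref{point}, $|\psi-Q|\les(1+r)t^{-5}$ in $\Omega_2$ for large $t$.

Finally let $t_k\to\infty$ and $v_k(t,r)=t_k^5u(t_k+t,r)$. We pass to the limit in \eqref{last} as in the proof of Lemma \ref{decay}, using \eqref{hzero}. A subsequence converges pointwise to a function $v$ such that
\[
v=\kappa r^2+\KK(V_Qv),\qquad|v|\les\jb r^2.
\]
The function $\phi_n-\KK(V_Q\phi_n)$ is independent of $t$ and solves \eqref{ode} with $W=0$. It vanishes at $0$ and is asymptotic to $r^2$ at $\infty$, so it equals $r^2$. Thus $v-\kappa\phi_n$ satisfies the hypotheses of Proposition \ref{linear}$(ii)$, and $v=\kappa\phi_n$.

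We conclude that $t^5u(t,r)\to\kappa\phi_n(r)$ for every $r>0$. Since $u=(m(r,Q)+o(1))(\psi-Q)$ for fixed $r$, this is \eqref{taillaw}. \qed

\end{document}
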